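\documentclass{article}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\nil{{\mathrm{Nil}}}
\def\sol{{\mathrm{Sol}}}
\def\slt{\widetilde{SL}_2}
\def\dv{{\mathrm{div}}}

\begin{document}

\title{Meeks' one-end conjecture for $\sol$ and other three-dimensional Lie groups with mirrors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
\label{sec1}

In this paper we prove that {\it in the group $\sol$ a connected properly embedded surface of
nonzero constant mean curvature, with finite topology and at most one end, is a sphere.}
We prove the same for every left invariant metric
\begin{equation}
\label{metric}
ds^2 = e^{-2az}dx^2 + e^{-2bz}dy^2 + dz^2
\end{equation}
and every mean curvature $H$ above the critical value $|a+b|/2$.
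Thurston's geometry $\sol$ is the case $a=-b=\pm 1$. The condition on $H$ is sharp, since the
planes $z=\mathrm{const}$ have mean curvature $|a+b|/2$.

Berdinsky and Taimanov \cite{BT} constructed Weierstrass representations of surfaces in $\nil$,
$\slt$, and $\sol$. In the first two groups they recovered the holomorphic differential of Abresch
and Rosenberg \cite{AR}, while in $\sol$ their method gave much less information. Since then the
spheres of constant mean curvature have been classified, in $\sol$ by Daniel and Mira \cite{DM} and
Meeks \cite{M2}, and in all homogeneous three-manifolds by Meeks, Mira, P\'erez, and Ros \cite{MMPR}.

The theory of noncompact embedded surfaces in $\R^3$ starts from the theorem of Meeks \cite{M1}
that a properly embedded surface of finite topology and nonzero constant mean curvature cannot have
exactly one end (see also \cite{KKS}). It was extended to hyperbolic space for $H>1$ in
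\cite{KKMS}, and to ${\mathbb H}^2\times\R$ for $H>1/\sqrt{3}$ in \cite{NR} and for $H>1/2$ in
\cite{EGR}. Meeks conjectured that it holds for every left invariant metric on a simply connected
three-dimensional Lie group when $H$ exceeds the critical value (see the open problems in
\cite{MP}). The results just quoted are the cases $a=b$ and $ab=0$ of \eqref{metric}. We prove the
conjecture for all other $a$ and $b$.

The Euclidean proof uses reflections in parallel planes of every direction. For $a \neq b$ and
$ab\neq 0$ we have only the mirrors $x=\mathrm{const}$ and $y=\mathrm{const}$. Parallel mirrors are
at distance zero from each other, and none of the mirrors is transversal to the vertical direction.
In particular, reflections alone do not exclude a vertical tube which is closed at the bottom.

Our proof has three steps. First, a linking argument, which adapts the idea of the plane separation
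lemma of \cite{M1}, shows that the components of the horizontal sections of the surface have
uniformly bounded diameter, so that the end is vertical. Second, we show that the surface has two
mirror symmetries. If a horizontal Killing field grows along the end, the corresponding symmetry
comes from Alexandrov's method. If it decays, the moving planes cannot be started, and we use
instead an integral inequality for the midpoints of chords. The same inequality supplies the area
bound that this argument needs. Third, we compare the surface with the sphere that touches it at
its lowest point. No bound on the curvature or the area is assumed.

\section{Preliminary facts}
\label{sec2}

\subsection{The groups $X_{a,b}$}
\label{ssec2.1}

Let $X=X_{a,b}$ be $\R^3$ with the multiplication
$$
(x,y,z)(x',y',z') = (x+e^{az}x',\, y+e^{bz}y',\, z+z')
$$
and the left invariant metric \eqref{metric}. The fields $E_1=e^{az}\partial_x$,
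$E_2=e^{bz}\partial_y$, $E_3=\partial_z$ form a left invariant orthonormal frame, with
$\dv E_1=\dv E_2=0$ and $\dv E_3=-(a+b)$. The fields
$$
\partial_x, \qquad \partial_y, \qquad \xi = \partial_z + ax\,\partial_x + by\,\partial_y
$$
are Killing, and the reflections $x\to 2c-x$ and $y\to 2c-y$ are isometries.

The substitution $z\to -z$ replaces $(a,b)$ by $(-a,-b)$, and the interchange of $x$ and $y$
replaces $(a,b)$ by $(b,a)$. Hence each statement that we prove for the coordinate $x$ has analogs
for $-x$ and $\pm y$, and we use these without comment. Except in Theorem \ref{main}, we assume that
$$
ab\neq 0, \qquad 2H>|a+b|.
$$

Let $P$ be the $(y,z)$-plane with the metric $e^{-2bz}dy^2+dz^2$. The projection $X\to P$ is a
Riemannian submersion. We call its fibers $x$-lines and put $\mu=|\partial_x|=e^{-az}$.

\subsection{Surfaces of constant mean curvature}
\label{ssec2.2}

A surface of constant mean curvature $H$ is called an $H$-surface. Such surfaces are analytic, so
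two connected properly embedded $H$-surfaces with a common open piece coincide. A connected properly
embedded $H$-surface $\Sigma$ divides $X$ into two domains. We denote by $\Omega$ the one into which
the mean curvature vector points, and by $N=\sum N_kE_k$ the outer unit normal of $\Omega$.

Regard $n=(N_2,N_3)$ as a vector tangent to $P$. Where $\pm N_1>0$ the surface is locally a graph
$x=u(y,z)$, and
\begin{equation}
\label{graph}
n=\mp T(\mu\nabla u), \qquad T(v)=\frac{v}{\sqrt{1+|v|^2}}, \qquad \dv_P(\mu n)=2H\mu .
\end{equation}
The area element of $P$ lifts to $|N_1|\,dA$, where $dA$ is the area element of $\Sigma$.

The normal component of a Killing field is a Jacobi function. A nonnegative Jacobi function on a
connected surface is either positive or identically zero, and a surface with a positive Jacobi
function is stable. By \cite{RST}, the second fundamental form of a two-sided stable $H$-surface in
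$X$ is bounded, at the points at distance at least $1$ from its boundary, by a constant depending
only on $X$ and $H$.

\subsection{Symmetric domains and spheres}
\label{ssec2.3}

A {\it chord} of $\Omega$ is a component of its intersection with an $x$-line. We say that $\Omega$
is {\it $x$-symmetric} if every chord is bounded and has its midpoint on the plane $x=0$.

\begin{proposition}
\label{bigraph}
If $\Omega$ is $x$-symmetric, then $N_1>0$ on $\Sigma\cap\{x>0\}$ and
$\Omega=\{|x|<u(y,z)\}$, where $u\geq 0$ is continuous on $P$. On the set $\{u>0\}$ the function $u$
is smooth and satisfies \eqref{graph}.
\end{proposition}

{\sc Proof.}
Clearly $N_1\geq 0$ for $x>0$. If the Jacobi function $\mu N_1$ vanishes at such a point, then it
vanishes near this point, and hence on all of $\Sigma$. Then $\Omega$ is a union of $x$-lines, which
is impossible. The half-length $u$ of the chord, extended by zero, is lower semicontinuous because
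$\Omega$ is open. A failure of upper semicontinuity would give a segment of an $x$-line in
$\Sigma\cap\{x>0\}$, contrary to $N_1>0$. This proves the proposition.

\medskip

We use the following theorem from \cite{MMPR} (for $\sol$ see \cite{DM,M2}): for every $H$ greater
than half the Cheeger constant of $X$ there is an Alexandrov embedded $H$-sphere in $X$. The Cheeger
constant of $X_{a,b}$ is $|a+b|$ \cite{MP}. By Alexandrov's reflection method for the two families
of mirrors, this sphere $S_H$ is embedded and, after a left translation, bounds an open ball $B_H$
which is both $x$-symmetric and $y$-symmetric.

\section{Estimates for properly embedded surfaces}
\label{sec3}

In this section $\Sigma$ is a connected noncompact properly embedded $H$-surface of any topology.
In particular, $\Omega$ is unbounded.

\subsection{Bounded caps}
\label{ssec3.1}

For graphs in $\sol$, height estimates like the second assertion below are due to Daniel and Mira
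\cite{DM} and Meeks \cite{M2}.

\begin{proposition}
\label{caps}
There is a constant $C=C(a,b,H)$ such that every bounded component $E$ of $\Omega\cap\{x>c\}$ has
the following properties:

1) for each $t>c$ the mirror image of $E\cap\{x>t\}$ in the plane $x=t$ lies in $\Omega$;

2) $x-c\leq Ce^{az}$ on $E$.
\end{proposition}

{\sc Proof.}
Move the plane $x=t$ from $t=\sup_E x$ down to $t=c$, and compare the mirror image of
$E\cap\{x>t\}$ with the whole of $\Omega$. Suppose that the process stops at some $t>c$, either by
an interior contact or because $\Sigma$ is orthogonal to the plane at a point of $\partial E$. By the
maximum principle and analyticity, $\Omega$ is then invariant under the reflection in this plane.
Hence $\Omega\cap\{x>t\}$ is connected and lies in $E$, so $\Omega$ is bounded. This contradiction
proves 1). It also shows that $N_1>0$ on $\partial E\cap\{x>c\}$, so this surface is stable.

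Put $f=(x-c)e^{-az}$, so that $\nabla f=E_1-afE_3$. The maximum of $f$ on $\overline{E}$ is attained
at a point $p\in\partial E\cap\{x>c\}$, where
$$
N_1(p)=(1+a^2f(p)^2)^{-1/2}.
$$
Suppose that $f(p)\to\infty$ along a sequence of such caps, possibly of different surfaces. Since
$|\nabla f|^2=1+a^2f^2$, the distance from $p$ to the plane $x=c$ tends to infinity. Translate $p$
to the unit of $X$. By the curvature estimate, a subsequence converges to a complete immersed
$H$-surface. By the Harnack inequality, its universal covering $M$ carries a positive Jacobi function
and is stable. On $M$ we have $N_1\geq 0$, with equality at the base point because $a \neq 0$.
Hence $N_1\equiv 0$.

Thus $M$ is swept out by $x$-lines over a complete curve in $P$. Let $s$ be the arc length of this
curve, let $\cos\theta\,E_2+\sin\theta\,E_3$ be its velocity, and let
$N=\sin\theta\,E_2-\cos\theta\,E_3$. Then
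$$
\frac{d\theta}{ds}=2H-(a+b)\cos\theta\geq 2H-|a+b|>0 .
$$
So the Jacobi function $\langle\partial_y,N\rangle=e^{-bz}\sin\theta$, which depends only on $s$, has
infinitely many zeros. By Sturm's theory there is a compactly supported function $v(s)$ whose second
variation per unit of $x$ is negative. Multiplying $v$ by a slowly varying cutoff function of $x$, we
see that $M$ is unstable. This contradiction proves 2).

\begin{corollary}
\label{escape}
If $p\in\Omega$ and $c<x(p)-Ce^{az(p)}$, then the component of $\Omega\cap\{x>c\}$ containing $p$
is unbounded.
\end{corollary}

\subsection{Linking numbers}
\label{ssec3.2}

The idea of moving a sphere in a covering space is taken from \cite{M1}.

\begin{proposition}
\label{link}
There is a constant $r=r(a,b,H)$ with the following property. If a $1$-cycle $\Gamma\subset\Omega$
is homologous to zero in $\Omega$, and $\ell$ is a closed curve in $X$ at distance greater than $r$
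from $\Gamma$, then the linking number of $\ell$ and $\Gamma$ is zero.
\end{proposition}

{\sc Proof.}
Fix $H'$ with $|a+b|<2H'<2H$. Let $B$ be a translate of $\overline{B}_{H'}$ which contains the unit
of $X$, and let $r$ be its diameter. Since $H'<H$, no translate of $B$ can touch $\Sigma$ from the
side of $\Omega$, even locally. In particular, every translate of $B$ meets $F=X\setminus\Omega$,
for otherwise we could move it until its first contact with $\Sigma$.

Let $\pi:\widetilde{X}\to X\setminus\Gamma$ be the covering defined by the linking number with
$\Gamma$. The set $F$ is a connected manifold with boundary. Its loops do not link $\Gamma$, because
$\Gamma$ bounds in $\Omega$. Hence $F$ lifts homeomorphically to $\widetilde{X}$.

Parameterize $\ell$ periodically by $t\in\R$. The balls $B_t=\ell(t)B$ miss $\Gamma$ and lift to a
continuous family $\widetilde{B}_t$. Choose a lift $\widetilde{F}$ which meets $\widetilde{B}_0$.
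The set $\widetilde{F}\cap\pi^{-1}(\bigcup_t B_t)$ is compact. If $\ell$ links $\Gamma$, then
$\widetilde{B}_t$ leaves every compact set as $t\to\infty$, so there is a largest $t$ for which
$\widetilde{B}_t$ meets $\widetilde{F}$. For this $t$ the interior of $\widetilde{B}_t$ misses
$\widetilde{F}$. Near the projection of a common point, $B_t$ touches $\Sigma$ from the side of
$\Omega$. This is impossible, and the proposition is proved.

\subsection{The midpoints of chords}
\label{ssec3.3}

Call a chord {\it regular} if it is bounded and transversal to $\Sigma$ at both ends. Near a regular
chord the ends form two graphs $u^-<u^+$ with vectors $n^-$ and $n^+$. Put
$$
m=\frac{u^++u^-}{2}, \qquad Y=\mu\,(n^- - n^+).
$$
By \eqref{graph} we have $\dv_P Y=0$ and
$$
2\langle Y,\nabla m\rangle=
\langle T(\mu\nabla u^+)-T(-\mu\nabla u^-),\ \mu\nabla u^+ +\mu\nabla u^-\rangle .
$$
Since $T$ is the gradient of a strictly convex function,
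\begin{equation}
\label{monotone}
\langle Y,\nabla m\rangle\geq 0, \quad \text{with equality only where } \nabla m=0 .
\end{equation}

Let $V$ be a bounded component of $\Omega\cap\{z<h\}$ and let $\Sigma_V=\partial V\cap\{z<h\}$.
By Sard's theorem, over almost every point of $P$ there are finitely many chords of $V$, all of them
regular. The sign $\sum$ below denotes the sum over these chords. We also regard $m$ as a function of
the end of the chord. It is then defined on $\Sigma_V$ almost everywhere with respect to
$|N_1|\,dA$.

The function $m$ is a multivalued version of the Alexandrov function of \cite{KKS}, and
\eqref{monotone} is the monotonicity used for graphs in \cite{CK}. The next inequality is an
infinitesimal form of continuous Steiner symmetrization \cite{Brock}.

\begin{proposition}
\label{steiner}
Let $\eta(z)\geq 0$ be a smooth function which vanishes near $z=h$, and let $\varphi$ be a smooth
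nondecreasing function. Then
\begin{equation}
\label{eq-steiner}
0\leq\int_P\eta\sum\varphi'(m)\langle Y,\nabla m\rangle\leq
\int_{\Sigma_V}\eta'\,\varphi(m)\,\mu N_1N_3\,dA .
\end{equation}
\end{proposition}

{\sc Proof.}
The first inequality follows from \eqref{monotone}. To prove the second, make a $C^\infty$-small
perturbation of $\Sigma_V$ such that, over the support of $\eta$, its projection to $P$ has only
folds and finitely many cusps, and the images of the folds have only finitely many multiple points.
This is possible by Whitney's theorem \cite{Whitney}. For the perturbed domain consider the bounded
vector field ${\cal Y}=\sum\varphi(m)Y$ on $P$. Away from the critical values,
\begin{equation}
\label{divergence}
\dv_P{\cal Y}=\sum\varphi'(m)\langle Y,\nabla m\rangle+2\mu\sum\varphi(m)(H^- - H^+),
\end{equation}
where $H^\pm$ are the mean curvatures at the ends of the chord. The first sum is nonnegative and the
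second is bounded.

Consider a simple point of the image of a fold. Let $e$ be the unit normal to this curve which points
to the side with two additional sheets. The field ${\cal Y}$ has limits from both sides. When we
cross the curve in the direction of $e$, one of two things happens.

1) A chord of zero length appears. For this chord $n^+=n^-$, so ${\cal Y}$ has no jump.

2) A chord with midpoint $m$ and end vectors $n^\pm$ splits into two chords with midpoints
$m_1<m<m_2$. At the point of splitting the outer normal is $e$. Hence the jump of
$\mu^{-1}\langle{\cal Y},e\rangle$ is
$$
\varphi(m_1)\bigl(\langle n^-,e\rangle-1\bigr)+\varphi(m_2)\bigl(1-\langle n^+,e\rangle\bigr)
-\varphi(m)\langle n^- - n^+,e\rangle=
$$
$$
=\bigl(\varphi(m)-\varphi(m_1)\bigr)\bigl(1-\langle n^-,e\rangle\bigr)+
\bigl(\varphi(m_2)-\varphi(m)\bigr)\bigl(1-\langle n^+,e\rangle\bigr)\geq 0 .
$$

The finitely many remaining critical values do not contribute to the divergence of a bounded field.
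Therefore the integral of \eqref{divergence} against $\eta$ is at most
$$
-\int_P\langle{\cal Y},\nabla\eta\rangle=\int_P\eta'\mu\sum\varphi(m)(N_3^+-N_3^-)=
\int_{\Sigma_V}\eta'\,\varphi(m)\,\mu N_1N_3\,dA .
$$

Now let the perturbation tend to zero. The integral of the last term of \eqref{divergence} tends to
zero, since the mean curvature tends uniformly to $H$ and the area stays bounded. Over the regular
values of the original projection the chords converge smoothly. Fatou's lemma on the left and
dominated convergence on the right give \eqref{eq-steiner}. The proposition is proved.

\medskip

We now combine \eqref{eq-steiner} with the flux of $\xi$. Fluxes of Killing fields were used to bound
area in \cite{KKS,KKMS}. Put
$$
J_k(\eta)=\int_{\Sigma_V}\eta\,(1-N_k^2)\,dA-2H\int_V\eta \quad (k=1,2), \qquad
w(\eta)=\int_V|\eta'| .
$$

\begin{proposition}
\label{tension}
Let $\eta$ be as in Proposition \ref{steiner} and nonincreasing. Then
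$$
J_1(\eta)\geq -w(\eta), \qquad J_2(\eta)\geq -w(\eta), \qquad
aJ_1(\eta)+bJ_2(\eta)\leq 2Hw(\eta).
$$
If $\Omega$ is $y$-symmetric, then also $J_2(\eta)\leq w(\eta)$.
\end{proposition}

{\sc Proof.}
For a vector field $\Xi$ which vanishes near $z=h$ the first variation formula reads
$$
\int_{\Sigma_V}\dv_\Sigma\,\Xi\ dA=2H\int_V\dv\,\Xi .
$$
For $\Xi=\eta x\partial_x$ we have $\dv\,\Xi=\eta$ and
$\dv_\Sigma\,\Xi=\eta(1-N_1^2)-\eta'x\mu N_1N_3$. Hence
\begin{equation}
\label{j1}
J_1(\eta)=\int_{\Sigma_V}\eta'\,x\,\mu N_1N_3\,dA .
\end{equation}
Write here $x=m+(x-m)$. The integral with $m$ is nonnegative by \eqref{eq-steiner} with
$\varphi(m)=m$, and it vanishes if $\Omega$ is $x$-symmetric. The integral with $x-m$ is at most
$w(\eta)$ in modulus, because $\mu|x-m|$ is half the length of the chord. The same holds for $y$.

For $\Xi=\eta\xi$ we have $\dv\,\Xi=\eta'$ and $\dv_\Sigma\,\Xi=\eta'(1-N_3\langle\xi,N\rangle)$.
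By \eqref{j1} and its analog for $y$,
$$
aJ_1(\eta)+bJ_2(\eta)=\int_{\Sigma_V}\eta'(1-N_3^2)\,dA-2H\int_V\eta'\leq 2Hw(\eta).
$$
This proves the proposition.

\section{Surfaces with one end}
\label{sec4}

In \S\S \ref{ssec4.1}--\ref{ssec4.3} we suppose that $\Sigma$ is as in \S \ref{sec3} and that

\medskip

(A) the group $H_1(\Omega;\Z)$ is finitely generated;

(B) $\Omega$ has one end: for every compact set $A\subset X$, all points of $\Omega$ outside some
larger compact set lie in one component of $\Omega\setminus A$.

\medskip

\noindent
We shall arrive at a contradiction. Fix a connected compact set $K\subset\Omega$ which carries
generators of $H_1(\Omega;\Z)$.

\subsection{The end is vertical}
\label{ssec4.1}

\begin{proposition}
\label{extent}
There is a constant $L$ such that, for all $h\in\R$, the oscillation of $x$ along any path in
$\Omega\cap\{az\leq ah\}$ is at most $Le^{ah}$, and the oscillation of $y$ along any path in
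$\Omega\cap\{bz\leq bh\}$ is at most $Le^{bh}$.
\end{proposition}

{\sc Proof.}
It suffices to consider $x$ and to assume that $a>0$. Choose $\rho$ so that
$K\subset\{|x|\leq\rho,\ z\geq-\rho\}$, and put $\lambda=e^{ah}$ and $R=re^{a(2r+1)}$.
Let $\gamma$ be a path in $\Omega\cap\{z\leq h\}$ from $p$ to $q$ with $x(q)-x(p)>L\lambda$.

If $L$ is large enough, independently of $h$, then there is a number $c$ such that
\begin{equation}
\label{choice}
x(p)+C\lambda<c-R\lambda, \qquad c+R\lambda<x(q)-C\lambda,
\end{equation}
and such that the set
$$
\Pi=\{|x-c|\leq R\lambda,\ z\leq h+2r+1\}
$$
misses $K$. Indeed, for $h+2r+1<-\rho$ the last condition is automatic. Otherwise $\lambda$ is
bounded below, so $\rho$ is at most a fixed multiple of $\lambda$, and we can take the interval
$[c-R\lambda,c+R\lambda]$ disjoint from $[-\rho,\rho]$.

Consider the rectangle
$$
Q=\{x=c,\ |y|\leq s,\ -s\leq z\leq h+r+1\}.
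$$
Take $s$ so large that $Q$ contains $\gamma\cap\{x=c\}$ and $\partial Q$ is at distance greater
than $r$ from $\gamma$. The closed $r$-neighborhood $A$ of $Q$ is compact. It lies in $\Pi$, because
$|dz|\leq ds$ and $|dx|\leq e^{az}ds$.

By \eqref{choice} and Corollary \ref{escape}, we can join $q$ to arbitrarily distant points within
$\Omega\cap\{x>c+R\lambda\}$, and $p$ to arbitrarily distant points within
$\Omega\cap\{x<c-R\lambda\}$. These paths miss $A$. By (B), there is then a path from $q$ to $p$ in
$\Omega\setminus A$. Together with $\gamma$ it forms a cycle whose intersection number with $Q$ is
$\pm1$. Subtracting a cycle in $K$, we obtain a cycle $\Gamma$ which is homologous to zero in
$\Omega$, has the same intersection number with $Q$, and lies at distance greater than $r$ from
$\partial Q$. This contradicts Proposition \ref{link}, and the proposition is proved.

\begin{proposition}
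\label{exhaust}
After replacing $z$ by $-z$ if necessary, there are numbers $h_j\to+\infty$, components $W_j$ of
$\Omega\cap\{z=h_j\}$, and bounded components $\Omega_j$ of $\Omega\setminus W_j$, such that every
compact subset of $\Omega$ lies in $\Omega_j$ for all large $j$. In particular, for every $h$ all
components of $\Omega\cap\{z<h\}$ are bounded.
\end{proposition}

{\sc Proof.}
Choose large $h_j\to+\infty$ so that $\pm h_j$ are regular values of $z$ on $\Sigma$. Let $U_j$ be
the component of $\Omega\cap\{|z|<h_j\}$ containing $K$. These sets exhaust $\Omega$, and they are
bounded by Proposition \ref{extent}. The boundary of $U_j$ in $\Omega$ consists of finitely many
components $W$ of the sections $\Omega\cap\{z=\pm h_j\}$.

Each $W$ misses $K$, so its intersection number with every cycle in $\Omega$ is zero. Hence it
divides $\Omega$ into two parts. Since $\Omega$ is unbounded, for at least one $W=W_j$ the part which
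does not contain $U_j$ is unbounded. By (B), the other part $\Omega_j\supset U_j$ is bounded. After
passing to a subsequence, the sign of $z$ on $W_j$ is independent of $j$, and we make it positive.

A component of $\Omega\cap\{z<h\}$ meets $\Omega_j$ and misses $W_j$ for large $j$, so it lies in
$\Omega_j$. This proves the proposition.

\medskip

From now on the sign of $z$ is fixed as in Proposition \ref{exhaust}. The signs of $a$ and $b$ are
arbitrary.

\subsection{Two mirror symmetries}
\label{ssec4.2}

\begin{proposition}
\label{symmetric}
After a translation in $x$ and $y$, the domain $\Omega$ is $x$-symmetric and $y$-symmetric.
\end{proposition}

{\sc Proof.}
1) Let $a<0$. By Proposition \ref{extent}, $W_j\subset\{|x-x_j|\leq\varepsilon_j\}$ for some $x_j$,
where $\varepsilon_j=Le^{ah_j}\to0$. The components of $\Omega_j\cap\{\pm(x-x_j)>\varepsilon_j\}$
are bounded components of $\Omega\cap\{\pm(x-x_j)>\varepsilon_j\}$, so Proposition \ref{caps} applies
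to them. For a fixed $p\in\Omega$ and large $j$ its second assertion gives
$$
|x(p)-x_j|\leq\varepsilon_j+Ce^{az(p)}.
$$
Thus the $x_j$ are bounded. After passing to a subsequence and translating, we have $x_j\to0$.

By the first assertion, $\Omega$ contains the mirror image of any of its points $p$ in every plane
$x=t$ with $t$ strictly between $0$ and $x(p)$. The chords are bounded by Proposition \ref{extent}.
Hence $\Omega$ is $x$-symmetric. In the same way $\Omega$ is $y$-symmetric if $b<0$.

2) Let $a>0$. Denote by $V=V_h$, for large $h$, the component of $\Omega\cap\{z<h\}$ containing $K$.
These domains are bounded and exhaust $\Omega$. In what follows, $C_1,C_2,\dots$ do not depend on $h$.

The oscillation of $x$ on $V$ is at most $Le^{ah}$. If $b>0$, the oscillation of $y$ on $V$ is at
most $Le^{bh}$. If $b<0$, then $\Omega$ is $y$-symmetric by 1), and Proposition \ref{extent} gives
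$|y|\leq Le^{bz}$ on $\Omega$. The volume element is $e^{-(a+b)z}dx\,dy\,dz$, so in both cases
\begin{equation}
\label{volume}
\mathrm{vol}\,(V\cap\{z\geq h-3\})\leq C_1 .
\end{equation}

Fix a smooth nonincreasing function $\chi$ equal to $1$ on $(-\infty,-1]$ and to $0$ on
$[-1/2,\infty)$, and put $\eta_i(z)=\chi(z-h+i)$ for $i=0,1,2$. By \eqref{volume},
$w(\eta_i)\leq C_2$. Proposition \ref{tension} now gives
$$
|J_1(\eta_i)|+|J_2(\eta_i)|\leq C_3 .
$$
For $b>0$ this follows from its first three inequalities, and for $b<0$ we also use the last one.
Next,
$$
J_1(\eta)+J_2(\eta)=\int_{\Sigma_V}\eta\,(1+N_3^2)\,dA-4H\int_V\eta .
$$
The function $\eta_0-\eta_2$ is nonnegative, is supported in $\{z\geq h-3\}$, and equals $1$ on the
support of $\eta_1'$. Subtracting the last identity for $\eta_2$ from that for $\eta_0$, we obtain
$$
\mathrm{area}\,(\Sigma_V\cap\mathrm{supp}\,\eta_1')\leq C_4 .
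$$

On the support of $\eta_1'$ we have $\mu\leq e^{-a(h-2)}$. Hence \eqref{eq-steiner}, with
$\eta=\eta_1$ and the bounded function $\varphi=\arctan$, gives
$$
\int_P\eta_1\sum\frac{\langle Y,\nabla m\rangle}{1+m^2}\leq C_5\,e^{-ah}.
$$
Let $h\to+\infty$. By \eqref{monotone}, $m$ is constant near every regular chord of $\Omega$. So the
reflection in the plane $x=m$ maps an open piece of $\Sigma$ into $\Sigma$, and therefore it
preserves $\Sigma$ and $\Omega$.

Two different values of $m$ would give a nontrivial translation in $x$ which preserves $\Omega$. For
large $h$ the domain $V_h$ contains both $K$ and its image, so it would be preserved too. This is
impossible because $V_h$ is bounded. Thus, after a translation, $m=0$ for all regular chords.

All chords on almost every $x$-line are regular. Hence, for each $p\in\Omega$, the segment joining
$p$ to its mirror image in the plane $x=0$ lies in the interior of $\overline{\Omega}$, which is
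$\Omega$. Therefore $\Omega$ is $x$-symmetric. In the same way $\Omega$ is $y$-symmetric if $b>0$.
The proposition is proved.

\subsection{A comparison with the sphere}
\label{ssec4.3}

Together with a point $(x,y,z)$, the domain $\Omega$ now contains all points $(x',y',z)$ with
$|x'|\leq|x|$ and $|y'|\leq|y|$. Hence $\Omega\cap\{z<h\}$ is connected, and it is bounded by
Proposition \ref{exhaust}. So $z$ attains its minimum on $\overline{\Omega}$ at a point $o\in\Sigma$
of the $z$-axis. We translate $\Omega$ and $B=B_H$ along this axis so that $o$ is the origin and is
also the lowest point of the sphere $S=\partial B$. Let $o'$ be the highest point of $S$. The quarter
$$
S_+=S\cap\{x\geq0,\ y\geq0\}
$$
is a closed disc. It is bounded by two arcs from $o$ to $o'$, which lie in the planes $x=0$ and
$y=0$.

\begin{proposition}
\label{cross}
Every component of $S_+\cap\Omega$, and every component of $S_+\setminus\overline{\Omega}$, meets
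both planes $x=0$ and $y=0$.
\end{proposition}

{\sc Proof.}
By Proposition \ref{bigraph}, $\Omega=\{|x|<u\}$ and $B=\{|x|<v\}$, where $u$ and $v$ are continuous
functions on $P$, even in $y$. Suppose that a component $A$ misses the plane $x=0$. Let $G\subset P$
be the union of the projection of $A$ and its mirror image in the line $y=0$. Then $G$ is bounded and
open, $v>0$ and $u\neq v$ in $G$, and $u=v$ on $\partial G$.

We claim that $u>0$ in $G$. If $A\subset\Omega$, this holds because $u>v$. Let
$A\subset S_+\setminus\overline{\Omega}$, and suppose that $(x,y,z)\in A$ and $u(y,z)=0$, that is,
$(0,y,z)\notin\Omega$. Then no point $(x',y',z)$ with $y'>y$ lies in $\overline{\Omega}$. Indeed,
$N_2>0$ on $\Sigma\cap\{y>0\}$, so a small decrease of $y'$ would give a point of $\Omega$, and the
two symmetries would give $(0,y,z)\in\Omega$. Therefore the horizontal arc of $S_+$ which starts at
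$(x,y,z)$ in the direction of increasing $y$ stays in $A$. This arc ends on the plane $x=0$, which is
a contradiction.

Thus $u$ and $v$ are smooth solutions of \eqref{graph} in $G$. This equation is elliptic and contains
only the derivatives of the unknown function. By the maximum principle $u=v$ in $G$, which is
impossible. The argument for the plane $y=0$ is the same, and the proposition is proved.

\medskip

Near $o$ the surfaces $\Sigma$ and $S$ are graphs $z=f(x,y)$ and $z=g(x,y)$. They are tangent at $o$
and have the same mean curvature vector there. The analytic function $f-g$ is not identically zero,
because $\Sigma$ is noncompact. It satisfies a linear elliptic equation whose principal part at the
origin is the Laplacian. So its lowest homogeneous part is a harmonic polynomial of degree $k\geq2$.
This polynomial is even in $x$ and in $y$, so it is a multiple of $\mathrm{Re}\,(x+iy)^k$, and it
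takes both signs in the quadrant $x,y>0$. Hence $o$ lies in the closure of a component of
$S_+\cap\Omega$ and in the closure of a component of $S_+\setminus\overline{\Omega}$.

These two components are disjoint and do not contain $o$. Denote them by $A$ and $A'$ in such a way
that $o'\notin A$. By Proposition \ref{cross}, $A$ contains an arc $\alpha$ which joins the two sides
of $S_+$ and therefore separates $o$ from $o'$. The set $A'$ is connected, misses $\alpha$, and
accumulates at $o$. So it lies on the same side of $\alpha$ as $o$. By Proposition \ref{cross} again,
$A'$ contains an arc $\alpha'$ which joins the two sides of $S_+$, and this arc separates $o$ from
$\alpha$. But $A$ is connected, contains $\alpha$, and accumulates at $o$, so it meets $\alpha'$.

This contradiction shows that (A) and (B) cannot both hold. We have proved

\begin{theorem}
\label{domain}
Let $ab\neq0$ and $2H>|a+b|$. Then the mean convex side of a connected noncompact properly embedded
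$H$-surface in $X_{a,b}$ has at least two ends, or its first homology group is not finitely
generated.
\end{theorem}

\begin{theorem}
\label{main}
Let $a,b\in\R$ and $2H>|a+b|$. Then a connected properly embedded $H$-surface of finite topology in
$X_{a,b}$ cannot have exactly one end.
\end{theorem}

{\sc Proof.}
For $ab=0$ the space is $\R^3$ or, up to scale, ${\mathbb H}^2\times\R$, and the assertion is proved
in \cite{M1,EGR}. Let $ab\neq0$, and let $\Sigma$ have finite topology and one end. By the
Mayer--Vietoris sequence, $H_1(\Omega;\Z)$ is a direct summand of $H_1(\Sigma;\Z)$. This gives (A).

Given a compact set $A$, choose a closed coordinate ball $A'\supset A$ such that any two points of
$\Sigma\setminus A'$ can be joined in $\Sigma\setminus A$. A point of $\Omega\setminus A'$ can be
joined to $\Sigma$ by a path in $X\setminus A'$, and we stop this path when it first meets $\Sigma$.
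Hence any two points of $\Omega\setminus A'$ are joined in $\overline{\Omega}\setminus A$, and, after
a small deformation of the path, in $\Omega\setminus A$. This gives (B), and we have a contradiction
with Theorem \ref{domain}.

\begin{corollary}
For every $H>0$, a connected properly embedded $H$-surface in $\sol$ with finite topology and at most
one end is a left translate of the sphere $S_H$. In particular, $\sol$ contains no properly embedded
plane of nonzero constant mean curvature. The same holds in $X_{a,b}$ for $2H>|a+b|$.
\end{corollary}

Indeed, by Theorem \ref{main} such a surface is compact. By Alexandrov's method it is then a
topological sphere, and the $H$-sphere is unique up to left translations \cite{DM,M2,MMPR}.

\medskip

{\sc Remark 1.} Theorem \ref{main} does not extend to surfaces with two ends: $\sol$ contains properly
embedded cylinders of constant mean curvature which are invariant under the flow of $\xi$
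\cite{Vrzina}.

\medskip

{\sc Remark 2.} We have not proved Meeks' conjecture for all left invariant metrics. The mirrors are
essential in Propositions \ref{caps} and \ref{steiner}, so our argument does not apply to $\nil$, to
$\slt$, or to those metrics on $\sol$ which are not of the form \eqref{metric}.

\end{document}
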